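\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lb}{\underline L}
\newcommand{\cone}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\topic}[1]{\smallskip\noindent$\circ$\ \textbf{#1}}

\title[Nonunique continuations with a regular centre]{Nonunique Continuations with a Regular Centre\\ for the Spherically Symmetric\\ Einstein--Scalar Field Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

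\begin{abstract}
We exhibit explicit time-symmetric initial data on $\R^3$, smooth except at
the origin, for which the Einstein equations coupled to a massless complex
scalar field have at least any prescribed finite number of distinct
spherically symmetric solutions. Every solution has a smooth centre at all
positive times, nonnegative mass, and no trapped spheres. It is analytic off
the light cone of the origin and $C^1$ across that cone. The data are
arbitrarily close to those of Minkowski space in a scale-invariant norm of
first derivatives, and they miss the bounded variation class by a logarithm.
Reflection in time gives a naked singularity with several such continuations.
Thus regularity of the centre does not restore determinism beyond a Cauchy
horizon.

The solutions are self-similar, and the proof uses no numerical computation.
A central field of large amplitude creates a core in which a perturbation
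rotates by a fixed angle from each length scale to the next. An invariant
one-form shows that the rotation is visible in the far field. A shooting
argument then matches several cores to one exterior.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Cauchy problem and the solution class}

In suitable units, the Einstein equations for a Lorentzian metric $g$ and a
massless complex scalar field $\phi$ are
\begin{equation}\label{eq:E}
 \operatorname{Ric}(g)=2\Re(d\phi\otimes d\bar\phi),\qquad \Box_g\phi=0.
\end{equation}
Smooth data have a unique maximal globally hyperbolic development
\cite{CG69}. This development may stop at the future light cone of a naked
singularity. The equations alone do not say how to continue, because
radiation can then leave the singularity freely.

Spherical symmetry suggests a remedy. One can require the singularity to be a
single event, so that the centre is smooth at all later times. This
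requirement acts as a boundary condition on the axis. In the self-similar
examples recalled in Section~\ref{sec:earlier}, it selects one continuation.
The question is whether it always does so. We prove that it does not.

We first fix the class of solutions. Write $r$ for the area radius and
$m=\frac r2(1-g(\nabla r,\nabla r))$ for the Hawking mass. Consider
spherically symmetric data on $\Sigma=\R^3\setminus\{0\}$, and call the
missing point the \emph{vertex}. A \emph{regular-centre development} is a
spherically symmetric pair $(g,\phi)$ on
$([0,\infty)\times\R^3)\setminus\{(0,0)\}$ with the following properties.
\begin{enumerate}[label=(D\arabic*)]
\item The metric and the field are $C^1$, satisfy \eqref{eq:E} in
distributions, and induce the data on $\{0\}\times\Sigma$.
\item They are smooth outside one outgoing null hypersurface $\cone$ issuing
from the vertex. In particular they are smooth on the centre.
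\item One has $0\le 2m/r<1$ off the centre, so no sphere of symmetry is
trapped.
\item Apart from the generators of $\cone$, every radial light ray reaches
$\Sigma$ when followed to the past, if necessary through the centre.
\end{enumerate}
The last condition says that no radial signal enters the interior of $\cone$
from the vertex.

\subsection{The main result}

For $\kappa>0$ and $\omega>0$, prescribe the metric, second fundamental form,
field, and normal derivative by
\begin{equation}\label{eq:data}
 h=(1+\kappa^2)\,dr^2+r^2d\Omega^2,\qquad K=0,\qquad
 \phi=\frac{\kappa}{\omega}\,r^{i\omega},\qquad \partial_\nu\phi=0 .
\end{equation}
Here $d\Omega^2$ is the round metric on $S^2$. The scalar curvature of $h$
equals $2|d\phi|_h^2$, so the constraint equations hold.

\begin{theorem}[Nonuniqueness with a regular centre]\label{thm:main}
Let $N\ge2$. For every sufficiently large $\omega$ there is a nonempty open
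set $\mathcal K_\omega\subset(0,1)$ such that, for each
$\kappa\in\mathcal K_\omega$, the data \eqref{eq:data} have $N$
regular-centre developments with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item They coincide in the region between $\Sigma$ and $\cone$, and their
first derivatives agree on $\cone$.
\item They are self-similar, and real analytic off $\cone$.
\item On the centre of the $j$th development the scalar curvature is
$-2A_j^2\omega^2/\tau^2$, where $\tau$ is proper time from the vertex and
$0<A_1<\dots<A_N$. Hence no two of them are related by an isometry
respecting the spherical symmetry.
\end{enumerate}
Moreover, $\kappa^2\log\omega\to\frac12$ as $\omega\to\infty$, uniformly for
$\kappa\in\mathcal K_\omega$.
\end{theorem}

The proof is finished in Section~\ref{sec:completion}. On $\Sigma$ one has
$r|d\phi|_h\le\kappa$ and $2m/r\le\kappa^2$, so these scale-invariant
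quantities can be made arbitrarily small. The variation of $\partial_r(r\phi)$
over $[\delta,1]$ is a constant multiple of $\log(1/\delta)$.

\begin{corollary}[Several continuations of one naked singularity]\label{cor:naked}
For every $N$ there are $N$ spherically symmetric $C^1$ solutions of
\eqref{eq:E} on $\R^4\setminus\{0\}$ that are smooth off the past and future
light cones of $0$ and have no trapped spheres of symmetry. Their curvature is
unbounded near $0$. They coincide outside the future light cone of $0$ and are
pairwise distinct inside it.
\end{corollary}

\begin{remark}[Finite mass]
The data \eqref{eq:data} have infinite mass, but the nonuniqueness occurs in
every neighbourhood of the vertex. Multiply $\phi$ by a cutoff equal to one on
$r\le1$. The Hamiltonian constraint is a linear differential equation for
$r/h_{rr}$. It gives time-symmetric data that agree with \eqref{eq:data} for
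$r\le1$ and are Schwarzschild for large $r$. The portions of our developments
whose past meets $\Sigma$ only in $r\le1$ are distinct local solutions for
these data.
\end{remark}

\begin{remark}[Scope]
The proof needs a complex field, or equivalently two real ones. We do not
settle the question for a single real field. We also make no claim that the
data are generic.
\end{remark}

\subsection{The mechanism in brief}

This subsection is a guide and is not used in the proofs.

\topic{One parameter at each end.}
A self-similar solution with a regular centre is determined, up to a constant
phase, by the value $A$ of $|\phi|$ on the centre. On $\cone$ it has the form
$\phi=c\,r^{i\omega}$, and the exterior sees only $c$. The phase of $c$ can be
changed at will. We must therefore show that $A\mapsto|c|$ is not injective.

\topic{A static core.}
When $\omega$ is large, the field oscillates many times before the size of the
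solution changes. Near the centre it is then close to a static star held
together by its own gravity. Far from the centre this star is a standing wave
with $r^2|d\phi|^2\approx1/(2\log r)$, where $r$ is measured in wavelengths.
The cone lies at about $\omega$ wavelengths, which explains the size of
$\kappa$.

\topic{Rotation across the scales.}
For large $A$ the star is close to a singular solution with $2m/r=\frac12$
over a range of length about $A^2$ in $\log r$. Deviations from that solution
behave like $r^{-1\pm i\sqrt3}$. Changing $A$ changes the number of scales
crossed, so the deviation leaves the core pointing in any desired direction
of a plane.

\topic{Transmission to the cone.}
There is a third direction, and the far field could in principle be blind to
the whole plane. The static equations preserve a one-form up to a factor. Its
kernel is the plane of rotation, and this lets us locate the plane far from
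the core. It contains a direction that changes $|c|$. Hence $|c|$ oscillates
as a function of $A$.

\subsection{Relation to earlier work}\label{sec:earlier}

\topic{Well-posedness and naked singularities.}
For a real field, Christodoulou formulated the problem in the coordinates used
here \cite{Chr86}. He proved local existence and uniqueness when
$\partial_r(r\phi)$ has bounded variation up to the centre \cite{Chr93}.
Luk, Oh, and Yang constructed global solutions with large variation
\cite{LOY18}. Christodoulou also constructed self-similar naked singularities
\cite{Chr94} and proved that naked singularities are unstable \cite{Chr99}.
His examples, like ours, have limited regularity on a light cone. For naked
singularities in vacuum see \cite{RSR23}.

\topic{Continuation past the Cauchy horizon.}
In the real self-similar family of \cite{Chr94,Bra95}, the solution with a
regular centre has one essential parameter, which can be read off from the
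light cone. That family therefore contains at most one regular interior for
given cone data. Choptuik's discretely self-similar solution was constructed
with computer assistance in \cite{RT19}. Mart\'in-Garc\'ia and Gundlach found
numerically that it has many continuations but only one with a regular centre
\cite{MG03}. The complex self-similar ansatz is that of Hirschmann and Eardley
\cite{HE95}, who studied its critical solution numerically. We know of no
earlier example, for a free massless field, of two regular-centre developments
of the same data.

\topic{Spirals of static stars.}
The limiting core is Wyman's solution \cite{Wym81}, equivalently a star with
pressure equal to energy density. The spiral approach of such stars to the
singular solution is classical \cite{Cha72}. For massive boson stars the
corresponding oscillations, and the first law relating mass and charge, appear
in \cite{FLP87}. Our one-form is an infinitesimal version of that law.

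\topic{Nonuniqueness from scale-invariant data.}
Using a spiral to obtain many solutions goes back to Joseph and Lundgren
\cite{JL73}. Multiple self-similar solutions with the same data are known for
mean curvature flow \cite{ACI95}, harmonic map flow \cite{GR11}, and Ricci
flow \cite{AK22}, and we borrow this strategy. Shatah used self-similar
solutions to prove nonuniqueness for wave maps \cite{Sha88}. In the present
problem the matter equation is linear, and the effect is due to gravity alone.
The additional work is to carry the spiral through an oscillatory far field
and across the light cone.

\subsection{Organization and conventions}

Section~\ref{sec:overview} reduces the problem to ordinary differential
equations and outlines the argument. Section~\ref{sec:centre} constructs the
solutions at the centre and studies their static limit.
Section~\ref{sec:far} treats the far field, and Section~\ref{sec:spiral} the
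core. Section~\ref{sec:osc} combines the two. Section~\ref{sec:completion}
attaches the common exterior.

A dot denotes the derivative in the similarity variable $s$. Constants $C$ and
those in $O(\cdot)$ are absolute unless they refer to a fixed solution. The
symbol $\Delta$ denotes the difference of two solutions.

\section{Overview of the proof strategy}\label{sec:overview}

\subsection{The self-similar equations}

In Bondi coordinates, write
\begin{equation}\label{eq:bondi}
 g=-ya^2\,du^2-2ya\,du\,dr+r^2d\Omega^2,\qquad
 L=\partial_r,\qquad \Lb=\frac2a\,\partial_u-\partial_r ,
\end{equation}
with $a,y>0$. The vectors $L,\Lb$ are null, $g(L,\Lb)=-2y$, and
$m=\frac r2(1-1/y)$. For $r>0$, the system \eqref{eq:E} is equivalent to
\begin{equation}\label{eq:reduced}
\begin{gathered}
 rL(\log a)=y-1,\qquad \Lb L(r\phi)=(y-1)L\phi,\\
 2y\,Lm=r^2|L\phi|^2,\qquad 2y\,\Lb m=-r^2|\Lb\phi|^2 .
\end{gathered}
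\end{equation}
These are the equations of \cite{Chr86}, with the contributions of $\Re\phi$
and $\Im\phi$ added. As usual, the angular Einstein equation follows from the
Bianchi identity.

On a region where $u\ne0$, put $s=\log(\omega r/|u|)$ and take
\[
 a=a(s),\qquad y=y(s),\qquad \phi=r^{i\omega}e^{-i\omega s}f(s).
\]
Define
\[
 \eps=\frac1\omega,\qquad w=\frac{\omega r}{ua},\qquad b=2\eps w,\qquad
 \theta=\dot f,\qquad \zeta=2iwf-(1+b)\theta .
\]
Then $rL\phi$ and $r\Lb\phi$ equal $\theta$ and $\zeta$, respectively, times
the phase $r^{i\omega}e^{-i\omega s}$. The first three equations in
\eqref{eq:reduced} become
\begin{equation}\label{eq:S}
\begin{aligned}
 (1+b)\dot\theta&=(2iw+1-y)\theta+\zeta,&\qquad
 \dot y&=y(|\theta|^2+1-y),\\
 \dot\zeta&=(1-y)\zeta+\theta,&
 \dot w&=(2-y)w .
\end{aligned}
\end{equation}
The fourth becomes
\begin{equation}\label{eq:C}
 \mathcal C:=b(|\theta|^2+1-y)+|\theta|^2-|\zeta|^2=0 .
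\end{equation}
Differentiation using \eqref{eq:S} gives $\dot{\mathcal C}=2(1-y)\mathcal C$,
so \eqref{eq:C} is propagated.

Conversely, let $\eps>0$ and take a solution of \eqref{eq:S}--\eqref{eq:C}
with $w\ne0$. Set
\begin{equation}\label{eq:recover}
 a=\frac{e^s}{|w|},\qquad f=\frac{\zeta+(1+b)\theta}{2iw}.
\end{equation}
Then $\dot f=\theta$, and we obtain a solution of \eqref{eq:E} on the region
where $u$ has the sign of $w$.

\subsection{The three regions and the order of choices}

The interior of $\cone$ corresponds to $0<b<\infty$, with the centre at $b=0$.
The exterior corresponds to $-\infty<b\le-2$, with $\Sigma$ at $b=-2$. Both
meet $\cone$ as $s\to\infty$. There the only quantity to be matched is
$\lim|\theta|^{-2}$.

Let $J^\eps(A)$ be this limit for the interior solution of central amplitude
$A$. The system \eqref{eq:S} also makes sense for $\eps=0$, where it describes
static solutions. We define a function $D$ from the static solutions and prove
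in Proposition~\ref{prop:limit} that
\[
 J^\eps(A)-J^\eps(A')\longrightarrow D(A)-D(A')\qquad(\eps\to0).
\]
Proposition~\ref{prop:osc} shows that $D$ takes both signs at arbitrarily
large $A$. Given $N$, we first choose $N+1$ amplitudes at which $D$
alternates in sign. We then take $\omega$ large, and choose $\kappa$ last.

\section{The regular centre and the static limit}\label{sec:centre}

This section constructs the interior solutions near $r=0$. It then records two
facts about the case $\eps=0$: every solution reaches large values of $w$, and
the flow preserves a one-form up to a factor.

\subsection{Local solutions}

\begin{lemma}[A regular singular point]\label{lem:BB}
Let $X$ be a real analytic vector field with $X(z_0)=0$. Suppose that the
eigenvalues of $M=DX(z_0)$ have real part less than $2$, and that $Mv=v$.
Then $\dot z=X(z)$ has exactly one solution with
\[
 z=z_0+\rho v+O(\rho^2)\qquad\text{as }\rho=e^s\to0 .
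\]
It is analytic in $\rho$ near zero. It depends continuously on parameters on
which $X$, $z_0$, and $v$ depend analytically.
\end{lemma}

\begin{proof}
Write $z=z_0+\rho v+\rho^2Y$. The equation becomes
$\rho Y'+(2-M)Y=G(\rho,Y)$, where $G$ is analytic and $\partial_YG=O(\rho)$.
For bounded $Y$ this is equivalent to
\[
 Y(\rho)=\int_0^1\tau^{1-M}G\bigl(\tau\rho,Y(\tau\rho)\bigr)\,d\tau .
\]
The matrix $\tau^{1-M}$ is integrable. For small $|\rho|$ the right side is a
contraction on any fixed sufficiently large ball of bounded functions, real or
holomorphic, locally uniformly in the parameters.
\end{proof}

At $(\theta,\zeta,y,w)=(0,0,1,0)$, the linearization of \eqref{eq:S} has
eigenvalues $\pm1$. For $A>0$ and $\eps\ge0$, let $S_{A,\eps}$ be the solution
with
\[
 (\theta,\zeta,y,w)=(0,0,1,0)+\rho\,(iA,iA,0,1)+O(\rho^2).
\]

\begin{lemma}[Smoothness of the centre]\label{lem:centre}
The solution $S_{A,\eps}$ satisfies \eqref{eq:C} and $y>1$. For $\eps>0$, the
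associated spacetime extends analytically to the centre $\{r=0,\ u>0\}$. On
the centre, $u$ is proper time and the scalar curvature is
$-2A^2\omega^2/u^2$.
\end{lemma}

\begin{proof}
As $s\to-\infty$, $\mathcal C$ tends to zero and $y-1$ is integrable. Hence
$\mathcal C=0$. The function $e^s(1-1/y)$ has derivative $e^s|\theta|^2/y$,
which gives $y>1$.

By \eqref{eq:recover}, the functions $a,y,f$ are analytic in
$\rho=\omega r/u$, with values $1,1,A$ at $\rho=0$. Let $T$ be constant along
the curves $du/dr=-1/a$ and equal to $u$ at $r=0$. Then $a\,du+dr=e^c\,dT$,
with $c=0$ at $r=0$, and
\[
 g=y(-e^{2c}dT^2+dr^2)+r^2d\Omega^2 .
\]
In these coordinates \eqref{eq:E} implies
\begin{gather*}
 rc_r=y-1,\qquad
 ry_r=y\bigl(r^2|\phi_r|^2+r^2e^{-2c}|\phi_T|^2+1-y\bigr),\\
 (r^2e^c\phi_r)_r=r^2(e^{-c}\phi_T)_T .
\end{gather*}
These equations determine the Taylor coefficients in $r$ recursively from the
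values at $r=0$. They are unchanged by $r\mapsto-r$. Thus $c,y,\phi$ are even
in $r$, and $g,\phi$ are analytic in Cartesian coordinates.

Finally, the trace of \eqref{eq:E} gives the scalar curvature
$-2\Re(\theta\bar\zeta)/(yr^2)$. Let $r\to0$.
\end{proof}

\subsection{The static equations}

Consider the real system
\begin{equation}\label{eq:static}
\begin{aligned}
 \dot p&=-yp-wq,&\qquad \dot y&=y(\sigma+1-y),\qquad \sigma:=p^2+q^2,\\
 \dot q&=(2-y)q+wp,& \dot w&=(2-y)w .
\end{aligned}
\end{equation}
If $\dot\chi=w$, then
\begin{equation}\label{eq:embed}
 \theta=e^{i\chi}(p+iq),\qquad \zeta=e^{i\chi}(-p+iq)
\end{equation}
solve \eqref{eq:S} with $\eps=0$. A \emph{static solution} will mean a
solution of \eqref{eq:static} with $w>0$, $y\ge1$, and $\sigma>0$. These
inequalities are preserved as $s$ increases.

Let $\Gamma_A$ be the solution of \eqref{eq:static} with
$(p,q,y,w)=(0,0,1,0)+\rho(0,A,0,1)+O(\rho^2)$. By the uniqueness in
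Lemma~\ref{lem:BB}, it corresponds to $S_{A,0}$ under \eqref{eq:embed}.

\begin{lemma}[Global behaviour]\label{lem:global}
Every static solution exists for all large $s$. The functions $\sigma$ and $y$
remain bounded, and $w\to\infty$.
\end{lemma}

\begin{proof}
We have $\dot\sigma=2(2-y)\sigma-4p^2$. Put $W=\sigma/2+y-2\log y$. Then
\begin{align*}
 \frac{d}{ds}(W-\log y)&=-2p^2-\sigma-(y-1)(y-3)\le-(W-\log y)+C,\\
 \frac{d}{ds}(W-\log w)&=-2p^2-(y-2)^2 .
\end{align*}
The first line bounds $\sigma$ and $y$, and hence gives global existence. The
second shows that $W-\log w$ decreases, so $w$ is bounded away from zero.

Suppose that $W-\log w$ were bounded below. The orbit would then be precompact
in $\{w>0\}$. Its limit set would be invariant and contained in
$\{p=0,\ y=2\}$. On that set $\dot p=0$ forces $q=0$, and then $\dot y=-2$,
which is impossible. Therefore $W-\log w\to-\infty$.
\end{proof}

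\subsection{An invariant one-form}

Put $\psi=q/w$, $\eta=p/w$, and $t=\log w$. The vector field $X$ of
\eqref{eq:static} is
\[
 \dot\psi=w\eta,\quad \dot\eta=-2\eta-w\psi,\quad
 \dot y=y\bigl(w^2(\psi^2+\eta^2)+1-y\bigr),\quad \dot t=2-y .
\]
Define
\begin{equation}\label{eq:alpha}
 \alpha=\dot\eta\,d\psi-\dot\psi\,d\eta+\frac{\dot t\,dy-\dot y\,dt}{2wy}.
\end{equation}

\begin{lemma}[Invariance]\label{lem:alpha}
One has $\alpha(X)=0$, and the time-$s$ flow of $X$ pulls $\alpha$ back to
$e^{-2s}\alpha$. In particular, the differential of any Poincar\'e map of $X$
sends $\ker\alpha$ onto $\ker\alpha$.
\end{lemma}

\begin{proof}
The form $\alpha$ is the contraction of $X$ with $\Omega_1+\Omega_2$, where
$\Omega_1=d\eta\wedge d\psi$ and $\Omega_2=(2w)^{-1}dt\wedge d\log y$. Their
Lie derivatives are
\[
 \mathcal L_X\Omega_1=-2\Omega_1-\frac w2\,dt\wedge d(\psi^2+\eta^2),\qquad
 \mathcal L_X\Omega_2=-2\Omega_2+\frac w2\,dt\wedge d(\psi^2+\eta^2).
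\]
Hence $\mathcal L_X\alpha=-2\alpha$. The differential of a Poincar\'e map
differs from that of the flow by a multiple of $X$.
\end{proof}

\section{The far field}\label{sec:far}

When $|w|$ is large, $\theta$ rotates rapidly relative to $\zeta$. We remove
this oscillation by one change of variable. The resulting estimates hold up to
the light cone and are uniform in $\eps$.

\subsection{Averaged variables}

For a solution of \eqref{eq:S}, set
\begin{equation}\label{eq:vars}
 R=\frac{\Im(\theta\bar\zeta)}w,\qquad I=|\theta|^2-R,\qquad
 J=\frac1I,\qquad n=(y-1)J,\qquad t=\log|w| .
\end{equation}
The equations give
\begin{align*}
 (1+b)\frac d{ds}|\theta|^2&=2(1-y)|\theta|^2+2\Re(\theta\bar\zeta),\\
 (1+b)\dot R&=2\Re(\theta\bar\zeta)+\bigl((1-y)(2+b)-(2-y)(1+b)\bigr)R .
\end{align*}
The term $\Re(\theta\bar\zeta)$ cancels in the difference. Where $I>0$, we
obtain
\begin{equation}\label{eq:Jn}
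\begin{aligned}
 \dot J&=\frac{2n}{1+b}-J^2R\Bigl(1-\frac{y-1}{1+b}\Bigr),\\
 \dot n&=y(1-n)+yJR+(y-1)\dot J,\qquad\qquad \dot t=1-\frac nJ .
\end{aligned}
\end{equation}

For a static solution write $q=\sqrt\sigma\cos\vartheta$ and
$p=-\sqrt\sigma\sin\vartheta$. Then
\begin{equation}\label{eq:phase}
 \dot\vartheta=w-\sin2\vartheta,\qquad
 JR=\frac{\sin2\vartheta}{w-\sin2\vartheta}.
\end{equation}

\begin{lemma}[Static asymptotics]\label{lem:asym}
Along every static solution, $\sigma\to0$, $n\to1$, and $J/t\to2$ as
$s\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:global} and \eqref{eq:phase}, $JR\to0$ and $I/\sigma\to1$.
We have
\[
 \frac d{ds}\log\frac I{y^2}=-2\sigma+(2-y)JR\le-\frac I{y^2}+o(1).
\]
Hence $I/y^2\to0$. Since $y$ is bounded, $\sigma\to0$, and the equation for
$y$ gives $y\to1$.

Now \eqref{eq:Jn} reads $\dot n=-(1+o(1))n+1+o(1)$, so $n\to1$. Also
$\dot J/J\to0$ and $\dot t\to1$. Thus $J=e^{o(t)}$ and $J^2R\to0$. It follows
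that $\dot J\to2$.
\end{proof}

\subsection{Estimates uniform in the frequency}

Fix a large absolute constant $t_0$. Call a state \emph{admissible} if
\[
 t\ge t_0,\qquad t\le J\le3t,\qquad |n-1|\le\tfrac18,\qquad |\zeta|\le1,
\]
and either $0\le b\le1$ or $b=-2$. Lemma~\ref{lem:asym} shows that a static
solution is admissible for all large $s$, with strict inequalities in the
displayed conditions. Put
\[
 t_\eps=\log\frac1{2\eps}\in(-\infty,\infty],\qquad \mu(t)=\min(t,t_\eps),
\]
so that $|b|=e^{t-t_\eps}$.

\begin{lemma}[Propagation to the cone]\label{lem:far}
A solution of \eqref{eq:S} that is admissible at $t=t_1$ exists for all later
$s$. It satisfies $\dot t\ge\frac12$ and
\begin{equation}\label{eq:boot}
 \tfrac14\mu\le J\le4t,\qquad |n-1|\le\tfrac14,\qquad |\zeta|\le2t .
\end{equation}
If $\eps>0$, then $J$ has a finite positive limit $J_\infty$, which depends
continuously on the admissible state. Moreover,
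\begin{align}
 J_\infty&=2t_\eps+O(t_1+\log t_\eps)&&\text{if }0<b(t_1)\le1,\label{eq:Jint}\\
 |J_\infty-J(t_1)|&\le4&&\text{if }b(t_1)=-2.\label{eq:Jext}
\end{align}
\end{lemma}

\begin{proof}
Work on an interval on which \eqref{eq:boot} holds. There $|1+b|\ge1$ and
$J\ge(t_0-1)/4$, so $1\le y\le\frac32$ and $\dot t\ge\frac12$. The inequality
$|\theta|^2\le1/J+2te^{-t}|\theta|$ gives $|\theta|\le1$ and
$|R|\le2te^{-t}$. With $t$ as the independent variable, \eqref{eq:Jn} becomes
\begin{equation}\label{eq:avg}
 \frac{dJ}{dt}=\Phi_1+O(e^{-t/2}),\qquad \frac{dn}{dt}=\Phi_2+O(e^{-t/2}),
\end{equation}
where
\[
 \Phi_1=\frac{2n}{(1+b)(1-n/J)},\qquad
 \Phi_2=\frac{(1+n/J)(1-n)+2n^2/(J(1+b))}{1-n/J}.
\]

We improve each bound in \eqref{eq:boot}. First,
\begin{equation}\label{eq:nrelax}
 \frac d{dt}|n-1|\le-\frac12|n-1|+\frac C\mu ,
\end{equation}
so $|n-1|$ cannot reach $\frac14$. Next, $y\ge1$ gives $d|\zeta|/dt\le2$, so
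$|\zeta|<2t$. Since $|\Phi_1|\le3/|1+b|$, we have $J\le3t+1$.

If $b\ge0$, then $\Phi_1>0$, and $\Phi_1\ge\frac34$ while $b\le1$. Thus
$J\ge\frac34\mu-1$. If $b(t_1)=-2$, then $\int_{t_1}^\infty|1+b|^{-1}dt\le1$,
so $|J-J(t_1)|\le4$. This closes the bounds and proves global existence.

For $\eps>0$, the right side of the equation for $J$ is integrable, locally
uniformly in the initial state. This gives the limit, its continuity, and
\eqref{eq:Jext}. Finally, \eqref{eq:nrelax} implies
$|n-1|\le C/\mu+e^{-(t-t_1)/2}$. Insert this into $\Phi_1$ and use
$\int_{t_1}^\infty(1+b)^{-1}dt=t_\eps-t_1+O(1)$ to obtain \eqref{eq:Jint}.
\end{proof}

\begin{lemma}[Comparison of two solutions]\label{lem:compare}
Take two solutions with the same $\eps\ge0$, both admissible at $t=t_1$ with
$0\le b\le1$. Compare them at equal values of $t$. The total variation of
$\Delta J$ on $[t_1,\infty)$ is at most
\[
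 C\Bigl(|\Delta n(t_1)|+\frac{|\Delta J(t_1)|}{t_1}+e^{-t_1/2}\Bigr).
\]
\end{lemma}

\begin{proof}
In the convex region given by the first two bounds in \eqref{eq:boot},
\[
 |\partial_n\Phi_1|\le\frac C{1+b},\quad
 |\partial_J\Phi_1|\le\frac C{(1+b)\mu^2},\quad
 \partial_n\Phi_2\le-\frac12,\quad |\partial_J\Phi_2|\le\frac C{\mu^2}.
\]
Therefore
\begin{align*}
 \frac d{dt}|\Delta n|&\le-\frac12|\Delta n|+\frac C{\mu^2}|\Delta J|+Ce^{-t/2},\\
 \Bigl|\frac d{dt}\Delta J\Bigr|&\le\frac C{1+b}
   \Bigl(|\Delta n|+\frac{|\Delta J|}{\mu^2}\Bigr)+Ce^{-t/2}.
\end{align*}
Multiply the first inequality by the nonincreasing weight $1/(1+b)$ and
integrate. Insert the result into the second. Since
$\int_{t_1}^\infty(1+b)^{-1}\mu^{-2}dt\le2/t_1$, the variation of $\Delta J$
on any interval $[t_1,t_2]$ is at most
\[
 C\Bigl(|\Delta n(t_1)|+t_1^{-1}\sup_{[t_1,t_2]}|\Delta J|+e^{-t_1/2}\Bigr).
\]
For large $t_0$ the supremum can be absorbed.
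\end{proof}

In particular, for any two static solutions the limit
\[
 D(\Gamma,\Gamma')=\lim_{t\to\infty}\bigl(J_\Gamma(t)-J_{\Gamma'}(t)\bigr)
\]
exists. Clearly $D(\Gamma,\Gamma')=D(\Gamma,\Gamma'')-D(\Gamma',\Gamma'')$.

\begin{proposition}[The limit of high frequency]\label{prop:limit}
Let $\mathcal A\subset(0,\infty)$ be a compact interval. For all small
$\eps>0$ and all $A\in\mathcal A$, the solution $S_{A,\eps}$ passes through an
admissible state. Its limit $J^\eps(A)=J_\infty$ is continuous in $A$. As
$\eps\to0$,
\[
 J^\eps(A)=(2+o(1))\log\omega,\qquad
 J^\eps(A)-J^\eps(A')\to D(\Gamma_A,\Gamma_{A'})\qquad(A,A'\in\mathcal A).
\]
\end{proposition}

\begin{proof}
For each $A$, the static solution is strictly admissible at some value of $s$.
By continuous dependence, so are the solutions with nearby $A$ and small
$\eps$. A finite cover of $\mathcal A$ and Lemma~\ref{lem:far} give the first
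three assertions.

For the last, fix $t_1$ so large that $\Gamma_A$ and $\Gamma_{A'}$ are strictly
admissible there. Apply Lemma~\ref{lem:compare} to $S_{A,\eps}$ and
$S_{A',\eps}$ and let $\eps\to0$. Their states at $t_1$ converge to the static
ones. Now let $t_1\to\infty$. The static differences satisfy $\Delta n\to0$
and $\Delta J\to D(\Gamma_A,\Gamma_{A'})$, so the error tends to zero.
\end{proof}

\section{The core at large amplitude}\label{sec:spiral}

We now let $A\to\infty$ in the static problem. The solutions converge to a
singular one, and they approach it along every direction of the plane
$\ker\alpha$.

\subsection{The limiting equations}

While $\psi>0$, set $F=\psi^2$ and $\lambda=1/F$. Since $w^2=\lambda q^2$, the
static equations become
\begin{equation}\label{eq:core}
\begin{aligned}
 \dot\eta&=-2\eta-q,&\qquad
 \dot y&=y\bigl(q^2(1+\lambda\eta^2)+1-y\bigr),\\
 \dot q&=(2-y)q+\lambda q^2\eta,&
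 \dot\lambda&=-2q\eta\lambda^2 ,
\end{aligned}
\end{equation}
and $\dot F=2q\eta$. Translate $s$ by $\log A$. Then $\Gamma_A$ is the solution
given by Lemma~\ref{lem:BB} with
\[
 (\eta,q,y,\lambda)=(0,0,1,A^{-2})+\rho\,(-\tfrac13,1,0,0)+O(\rho^2).
\]
As $A\to\infty$, it converges to the corresponding solution with $\lambda=0$,
uniformly for $s$ bounded above. Write $Z=(\eta,q,y)$, and call that limit
$Z_0(s)$.

When $\lambda=0$, the equations for $(q,y)$ are closed, and
\[
 \frac d{ds}\Bigl(\frac{q^2}2-\log q+y-2\log y\Bigr)=-(y-2)^2 .
\]
The function being differentiated is proper on $\{q>0,\ y>0\}$. The only
invariant subset of $\{y=2\}$ there is $(q,y)=(1,2)$. Hence
\[
 Z_0(s)\to Z_*=(-\tfrac12,1,2).
\]
The linearization at $Z_*$ is
\[
 M_0=\begin{pmatrix}-2&-1&0\\0&0&-1\\0&4&-2\end{pmatrix},
\]
with eigenvalues $-2$ and $-1\pm i\sqrt3$. Choose linear coordinates
$(z,x)\in\C\times\R$ centred at $Z_*$ in which
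$M_0=\operatorname{diag}(-1+i\sqrt3,\,-2)$. The coordinate $z$ depends only on
$(q,y)$. In this section we use the norm $(|z|^2+x^2)^{1/2}$.

The equation for $\eta$ is linear, so along $Z_0$ we have
\[
 \dot z=(-1+i\sqrt3)z+O(|z|^2),\qquad \dot x=-2x+O(|z|^2).
\]
Also $z\ne0$, because $(q,y)$ cannot reach its equilibrium in finite time.
Thus $|z|$ is comparable to $e^{-s}$ and $x=O(se^{-2s})$. In particular,
\begin{equation}\label{eq:enter}
 |x|<|z|\quad\text{along }Z_0\text{ for all large }s .
\end{equation}

\subsection{The singular solution and the spiral}

Near $Z_*$ one has $\dot F\approx-1$, so we may use $\xi=-F$ as time. Then
\eqref{eq:core} takes the form $dZ/d\xi=G(Z,1/F)$, with $G$ smooth,
$G(Z_*,0)=0$, and $D_ZG(Z_*,0)=M_0$. Choose a small closed ball $B$ about
$Z_*$, and then a large $F_0$, such that for $Z\in B$ and $F\ge F_0$,
\begin{equation}\label{eq:small}
 \|D_ZG-M_0\|\le\tfrac1{10},\qquad |2q\eta+1|\le\tfrac1{10},
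\end{equation}
and such that $G$ points into $B$ on its boundary.

Two solutions in $B$ approach each other at rate at least $\frac9{10}$.
Therefore the solutions started from $Z_*$ at larger and larger $F$ converge
to a solution $Z_\infty(F)\in B$, defined for all $F\ge F_0$. It tends to $Z_*$
as $F\to\infty$, because $G(Z_*,1/F)\to0$. Let $\Gamma_\infty$ be the
corresponding static solution, continued forward by Lemma~\ref{lem:global}.

Use $Z$ as coordinates on the section $\{F=F_0\}$. On vectors tangent to a
level set of $F$, formula \eqref{eq:alpha} gives
\begin{equation}\label{eq:alphacore}
 \alpha=-w\eta\,d\eta+\frac1{2w}
 \Bigl((2-y)\frac{dy}y-(\sigma+1-y)\frac{dq}q\Bigr),\qquad w=\frac q{\sqrt F}.
\end{equation}
This form is nonzero. Let $\mathcal P$ be its two-dimensional kernel at
$Z_\infty(F_0)$.

\begin{proposition}[Approach along every direction]\label{prop:spiral}
For large $A$, the solution $\Gamma_A$ reaches $F=F_0$ at a point
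$Z_A(F_0)\ne Z_\infty(F_0)$, and $Z_A(F_0)\to Z_\infty(F_0)$ as $A\to\infty$.
For every unit vector $v\in\mathcal P$ there are $A_j\to\infty$ with
\[
 \frac{Z_{A_j}(F_0)-Z_\infty(F_0)}{|Z_{A_j}(F_0)-Z_\infty(F_0)|}\to v .
\]
\end{proposition}

\begin{proof}
\emph{Rotation.} By \eqref{eq:enter}, fix $s_1$ such that $Z_0(s_1)$ lies in
the interior of $B$ and in the cone $|x|<|z|$. At time $s_1$ the solution
$\Gamma_A$ has $Z=Z_0(s_1)+o(1)$ and $F=F_A$, where $F_A$ is continuous in $A$
and tends to infinity. It then stays in $B$ until $F=F_0$.

Put $d=Z_A-Z_\infty$, comparing at equal $F$, and write $(z,x)$ for its
coordinates. At $F=F_A$, the vector $d$ converges to $Z_0(s_1)-Z_*$. By
\eqref{eq:small},
\[
 \frac{dd}{d\xi}=(M_0+E)d,\qquad \|E\|\le\tfrac1{10}.
\]
On $|x|=|z|\ne0$, the derivative of $|x|-|z|$ is at most
$-(1-\frac{2\sqrt2}{10})|z|<0$. Thus $d$ stays in the cone, and there
\begin{equation}\label{eq:logz}
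 \Bigl|\frac{d\log z}{d\xi}-(-1+i\sqrt3)\Bigr|\le\frac15 .
\end{equation}
Consequently $d(F_0)$ is nonzero and tends to zero. The continuous
determination of $\arg z(F_0)$ is a continuous function of $A$ that tends to
infinity. Moreover,
\begin{equation}\label{eq:back}
 |d(F)|\le\sqrt2\,e^{\frac65(F-F_0)}|d(F_0)|\qquad(F_0\le F\le F_A).
\end{equation}

\emph{The limiting plane.} Given an angle, choose $A_j\to\infty$ for which
$\arg z(F_0)$ equals that angle modulo $2\pi$. Along a subsequence,
$d/|d(F_0)|$ converges locally uniformly to a solution $\delta$ of the
equation linearized along $Z_\infty$. The limit satisfies \eqref{eq:back}.
The vector $\delta(F_0)$ has unit length, and its $z$ component is nonzero
with the given argument.

By Lemma~\ref{lem:alpha}, $e^{2s}\alpha(\delta)$ is constant along
$\Gamma_\infty$. By \eqref{eq:small}, $s(F_0)-s(F)\ge\frac{10}{11}(F-F_0)$.
Hence \eqref{eq:alphacore} gives
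\[
 |\alpha(\delta(F_0))|\le C\sqrt F\,e^{-\frac{20}{11}(F-F_0)}
 e^{\frac65(F-F_0)} .
\]
Letting $F\to\infty$, we find $\delta(F_0)\in\mathcal P$.

Every angle occurs, so the projection $z\colon\mathcal P\to\C$ is onto and
hence an isomorphism. Given a unit vector $v\in\mathcal P$, choose the angle
$\arg z(v)$. Then $\delta(F_0)=v$.
\end{proof}

\section{Oscillation of the far-field amplitude}\label{sec:osc}

Define $D(A)=D(\Gamma_A,\Gamma_\infty)$. The differences in
Proposition~\ref{prop:spiral} are too small for Lemma~\ref{lem:compare}, whose
last error term does not vanish with them. For static solutions we remove that
term by comparing at equal phase $\vartheta$.

Choose a point of $\Gamma_\infty$ with $\vartheta=\vartheta_1\in\pi\mathbb Z$
and with $t=t_1$ large. Such points exist by \eqref{eq:phase}. On the
transversal section $\Pi=\{\vartheta=\vartheta_1\}$ we have $p=0$ and
$\sigma=1/J$, and $(J,n,t)$ are coordinates.

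\begin{lemma}[A Lipschitz comparison]\label{lem:lip}
Let $\Gamma$ be a static solution meeting $\Pi$ sufficiently close to
$\Gamma_\infty$, and let $(\Delta J,\Delta n,\Delta t)$ be their difference on
$\Pi$. Then
\[
 |D(\Gamma,\Gamma_\infty)-\Delta J|
 \le C\Bigl(|\Delta n|+|\Delta t|+\frac{|\Delta J|}{t_1}\Bigr).
\]
\end{lemma}

\begin{proof}
Join the two points by a segment in $\Pi$. Every point of the segment is
admissible, so the solutions through it satisfy \eqref{eq:boot} with $\mu=t$.
By \eqref{eq:Jn} and \eqref{eq:phase},
\begin{gather*}
 \frac{dJ}{d\vartheta}=e^{-t}(2n+E_1),\qquad
 \frac{dt}{d\vartheta}=e^{-t}\Bigl(1-\frac nJ+E_2\Bigr),\\
 \frac{dn}{d\vartheta}=e^{-t}\Bigl(1-n+\frac{n(n+1)}J+E_3\Bigr).
\end{gather*}
The functions $E_i(J,n,t,\vartheta)$ and their first derivatives in $(J,n,t)$
are $O(te^{-t})$.

Let $(\delta J,\delta n,\delta t)$ be the derivative along the segment at
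fixed $\vartheta$. On each solution introduce $\tau$ by
$d\tau=e^{-t}d\vartheta$, so that $dt/d\tau=1+O(1/t)$. Differentiating the
equations gives
\begin{align*}
 \frac{d\,\delta J}{d\tau}&=(2+O(t^{-1}))\,\delta n-(2n+O(t^{-1}))\,\delta t+O(t^{-2})\,\delta J,\\
 \frac{d\,\delta t}{d\tau}&=-(1+O(t^{-1}))\,\delta t+O(t^{-1})\,\delta n+O(t^{-2})\,\delta J,\\
 \frac{d\,\delta n}{d\tau}&=-(1+O(t^{-1}))\,\delta n-(1-n+O(t^{-1}))\,\delta t+O(t^{-2})\,\delta J .
\end{align*}
Put $Q=|\delta n|+|\delta t|$. Since $|n-1|\le\frac14$,
\[
 \frac{dQ}{d\tau}\le-\frac12Q+Ct^{-2}|\delta J|,\qquad
 \Bigl|\frac{d\,\delta J}{d\tau}\Bigr|\le3Q+Ct^{-2}|\delta J| .
\]
Integrate as in Lemma~\ref{lem:compare}. The total variation of $\delta J$ is
at most $C(|\Delta n|+|\Delta t|+|\Delta J|/t_1)$, and $Q$ is bounded and tends
to zero.

Now integrate along the segment. At equal $\vartheta$, the difference of the
two values of $t$ tends to zero. Since $dJ/dt$ is bounded, the difference of
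the two values of $J$ tends to $D(\Gamma,\Gamma_\infty)$. This proves the
estimate.
\end{proof}

\begin{proposition}[Infinitely many changes of sign]\label{prop:osc}
The function $D$ takes both positive and negative values at arbitrarily large
$A$.
\end{proposition}

\begin{proof}
For a vector tangent to $\Pi$ with $\delta t=0$, formula \eqref{eq:alpha}
reduces to
\[
 2w\,\alpha=-\delta\sigma+\frac{2-y}y\,\delta y .
\]
Substitute $\sigma=1/J$ and $y=1+n/J$. The kernel of $\alpha$ contains
\[
 v=(\delta J,\delta n,\delta t)
 =\Bigl(1,\ \frac1J\Bigl(n-\frac y{2-y}\Bigr),\ 0\Bigr)=(1,O(t_1^{-1}),0).
\]

The Poincar\'e map from $\{F=F_0\}$ to $\Pi$ is a local diffeomorphism along
$\Gamma_\infty$, and it preserves $\ker\alpha$ by Lemma~\ref{lem:alpha}.
Proposition~\ref{prop:spiral} therefore gives two sequences of amplitudes
tending to infinity. Along them, the differences between $\Gamma_A$ and
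$\Gamma_\infty$ on $\Pi$ tend to zero in the directions $v$ and $-v$,
respectively. For either sequence, Lemma~\ref{lem:lip} gives
\[
 D(A)=\Delta J\,\bigl(1+O(t_1^{-1})+o(1)\bigr).
\]
If $t_1$ was chosen large enough, $D(A)$ eventually has the sign of
$\Delta J$.
\end{proof}

\section{The common exterior and the developments}\label{sec:completion}

It remains to construct the solution outside the cone and to join it to the
interiors. The reciprocal $\beta=1/b$ is a coordinate that is regular across
the cone.

\subsection{The exterior solution}

Let $S^{\rm ext}_\kappa$ solve \eqref{eq:S} for $s\ge0$ with
\begin{equation}\label{eq:extdata}
 \theta=i\kappa,\qquad \zeta=-i\kappa,\qquad y=1+\kappa^2,\qquad w=-\omega
 \qquad\text{at }s=0 .
\end{equation}
Here $b=-2$, $R=0$, $J=\kappa^{-2}$, $n=1$, and \eqref{eq:C} holds.

\begin{lemma}[The exterior]\label{lem:ext}
Let $\omega$ be large and $\log\omega\le\kappa^{-2}\le3\log\omega$. Then
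$S^{\rm ext}_\kappa$ is global. Its limit $J^{\rm ext}(\kappa)=J_\infty$ is
continuous in $\kappa$ and satisfies $|J^{\rm ext}(\kappa)-\kappa^{-2}|\le4$.
The associated spacetime induces the data \eqref{eq:data} on
$\Sigma=\{s=0\}$.
\end{lemma}

\begin{proof}
The state \eqref{eq:extdata} is admissible, so Lemma~\ref{lem:far} gives the
assertions about the limit.

From the definitions, $rLs=1$ and $r\Lb s=-(1+b)$. At $b=-2$, the vector
$e=(L-\Lb)/2$ is therefore tangent to $\Sigma$, and $(L+\Lb)/2$ is normal.
Since $er=1$ and $g(e,e)=y$, the induced metric is $h$. Formula
\eqref{eq:recover} gives $f(0)=\kappa/\omega$.

The normal derivative of $\phi$ is proportional to $\theta+\zeta=0$. The
normal derivative of $r$ is zero, so the angular part of $K$ vanishes. The
momentum constraint then says that the remaining component of $K$ is a
multiple of $\Re(\partial_\nu\phi\;e\bar\phi)=0$.
\end{proof}

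\subsection{Crossing the light cone}

In the far field $y<2$ and $\dot\beta=-(2-y)\beta$, so $(\beta,r)$ are
coordinates. Since $au=2r\beta$ and $du/u=dr/r-ds$, the solution takes the form
\begin{equation}\label{eq:betametric}
\begin{gathered}
 g=-y\,\varpi\,(\varpi+2\,dr)+r^2d\Omega^2,\qquad
 \phi=r^{i\omega}\hat f,\\
 \varpi:=a\,du=2\beta\,dr+\frac{2r}{2-y}\,d\beta ,\qquad
 \hat f:=e^{-i\omega s}f .
\end{gathered}
\end{equation}
These formulas hold for both signs of $\beta$. They involve only the functions
$y(\beta)$ and $\hat f(\beta)$.

\begin{lemma}[Matching at the cone]\label{lem:cone}
Let $\eps>0$. Take two solutions of \eqref{eq:S}--\eqref{eq:C} as in
Lemma~\ref{lem:far}, one with $b>0$ and one with $b<0$, and suppose that they
have the same $J_\infty$. After the first scalar field is multiplied by a
constant phase, \eqref{eq:betametric} defines a $C^1$ distributional solution
of \eqref{eq:E} across $\beta=0$, and this hypersurface is null.
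\end{lemma}

\begin{proof}
Consider either solution and put $k^2=1/J_\infty\in(0,1)$. Since $R\to0$, we
have $|\theta|\to k$, and then $y\to1+k^2$. With
$\hat\theta=e^{-i\omega s}\theta$ and $\hat\zeta=e^{-i\omega s}\zeta$,
\[
 (1+b)\frac{d\hat\theta}{ds}=(1-y-i\omega)\hat\theta+\hat\zeta,\qquad
 \frac{d\hat\zeta}{ds}=(1-y-i\omega)\hat\zeta+\hat\theta .
\]
Here $|b|$ grows exponentially and $|\zeta|\le2t$. The first equation shows
that $\hat\theta$ has a limit $\theta_\infty$, with $|\theta_\infty|=k$. Since
$1-y\to-k^2<0$, the second gives
$\hat\zeta\to\theta_\infty/(k^2+i\omega)$.

By \eqref{eq:recover}, $i\omega\hat f=\hat\theta+\beta(\hat\theta+\hat\zeta)$.
Using also \eqref{eq:C}, we obtain
\[
 \frac{dy}{d\beta}=\frac{y(|\theta|^2-|\zeta|^2)}{2-y},\qquad
 \frac{d\hat f}{d\beta}=\frac{\hat\theta+\hat\zeta}{2-y}.
\]
Thus $y$, $\hat f$, and their first derivatives have limits as $\beta\to0$,
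and these limits depend only on $\theta_\infty$ and $\omega$.

A constant phase makes $\theta_\infty$ the same on both sides. The metric
\eqref{eq:betametric} and the field are then $C^1$. The metric is
nondegenerate because $\varpi\wedge dr\ne0$. The form $\varpi$ vanishes on
$\{\beta=0\}$, so that hypersurface is null.

Finally, each equation in \eqref{eq:E} equates a divergence of continuous
quantities to a continuous quantity. It holds on both sides of $\beta=0$, and
the boundary terms from the two sides cancel. Hence it holds in distributions.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:osc}, choose $0<B_0<\dots<B_N$ with
$(-1)^jD(B_j)>0$. Put $d_0=\min_j|D(B_j)|$. Apply
Proposition~\ref{prop:limit} on $[B_0,B_N]$, and set
$J_*=J^\eps(B_0)-D(B_0)$. Then
\[
 J^\eps(B_j)-J_*\to D(B_j),\qquad J_*=(2+o(1))\log\omega
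 \qquad(\omega\to\infty).
\]
For large $\omega$, every number in $\mathcal J=(J_*-d_0/2,\,J_*+d_0/2)$ is
therefore a value of $J^\eps$ on each of the $N$ intervals $(B_{j-1},B_j)$.

Define
\[
 \mathcal K_\omega=\{\kappa>0:\ \log\omega<\kappa^{-2}<3\log\omega,\
 J^{\rm ext}(\kappa)\in\mathcal J\}.
\]
By Lemma~\ref{lem:ext} and the intermediate value theorem, this set is open
and nonempty. Its elements satisfy $\kappa^{-2}=(2+o(1))\log\omega$.

Fix $\kappa\in\mathcal K_\omega$, and choose $A_j\in(B_{j-1},B_j)$ with
$J^\eps(A_j)=J^{\rm ext}(\kappa)$. Use Lemma~\ref{lem:cone} to join each
$S_{A_j,\eps}$ to the same exterior $S^{\rm ext}_\kappa$ along
$\cone=\{\beta=0\}$. Lemmas~\ref{lem:centre}, \ref{lem:ext}, and
\ref{lem:cone} give (D1), (D2), (i), and (ii). Property (D3) follows from
$1<y<\infty$.

To check (D4), follow a radial light ray to the past. Along $L$, the variable
$s$ decreases at the same rate as $\log r$. The ray therefore reaches $\Sigma$
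if $u<0$, and it reaches the centre if $u>0$. Along $\Lb$, the radius
increases and $ds/d\log r=1+b$, so a ray in the interior enters the far field.
There
\[
 \frac{d\beta}{d\log r}=-(1+\beta)(2-y)\le-\frac14
 \qquad\bigl(\beta\ge-\tfrac12\bigr).
\]
It crosses $\cone$ and reaches $\Sigma=\{\beta=-\frac12\}$ at a finite radius.

The curvature formula in (iii) comes from Lemma~\ref{lem:centre}. An isometry
respecting the spherical symmetry maps centre to centre. It preserves both the
scalar curvature and the proper time from the vertex, and so it preserves
$A_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:naked}]
The solution $S^{\rm ext}_\kappa$ continues to small negative $s$, which gives
a smooth solution on both sides of $\Sigma$. The data are time symmetric. By
local uniqueness for smooth data \cite{CG69}, reflection across $\Sigma$ is a
local isometry preserving $\phi$. We may therefore attach the time reflection
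of the first development to the past of $\Sigma$, and the result is smooth
near $\Sigma$. Keep this past fixed, and use each of the $N$ developments in
turn as the future. All the stated properties follow from
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
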